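# Epstein's question on the Čech cohomology of boundaries of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Epstein asked whether an algorithm can compute the Čech cohomology of the boundary of a hyperbolic group, and whether one can at least decide if it is the cohomology of the 2-sphere. We show that the answer to the first question is no and the answer to the second is yes. The main theorem realises every finitely presented module over a finitely presented group as $\check H^2(\partial G)$ for a torsion-free hyperbolic group $G$. It follows that the cohomological dimension of a hyperbolic group is not computable, that Menger curve boundaries cannot be recognised, and that $H^*(G;\mathbb ZG)$ need not be finitely generated over $\mathbb ZG$.

## 1. Introduction

The following question of Epstein appears in Bestvina's problem list [Bes04, Question 1.18].

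> Is there an algorithm that computes $\check H^k(\partial G)\cong H^{k+1}(G;\mathbb ZG)$ for a hyperbolic group $G$? In particular, can one decide whether $\partial G$ has the Čech cohomology of $S^2$?

Throughout, a hyperbolic group is given by a finite presentation which is promised to define a hyperbolic group. Čech cohomology is reduced, with integer coefficients unless otherwise stated.

### Previous results

Gerasimov showed that the number of ends of $G$ is computable, which deals with degree $0$; see Dahmani–Groves [DG]. Barrett [Bar18] gave algorithms that detect circle boundaries and splittings over two-ended subgroups. MacManus [Mac] extended his method to complements of limit sets of quasiconvex subgroups.

Barrett [Bar17] also answered a relative version of Epstein's question positively. He computed finite module presentations for the cohomology of the decomposition space of a line pattern in a free group. Davis, Dymara, Januszkiewicz and Okun [DDJO] proved that $H^*(G;\mathbb ZG)$ is a finitely generated module when $G$ is a Coxeter group. They raised the question of whether this holds for every group acting properly and cocompactly on a contractible complex.

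To my knowledge, neither an algorithm for general hyperbolic groups nor an undecidability result was known in any positive degree.

### New results

**Theorem A.** Fix $d\ge3$. There is an algorithm with the following input and output. The input is a finite presentation of a group $Q$ and a finite presentation of a $\mathbb ZQ$-module $M$. The output is a finite aspherical $d$-dimensional complex with hyperbolic fundamental group $G$, and an epimorphism $G\to Q$, such that

$$\check H^{d-1}(\partial G)\cong H^d(G;\mathbb ZG)\cong M$$

as $\mathbb ZG$-modules. The kernel of $G\to Q$ is infinite and has Kazhdan's property (T).

This gives a negative answer to Epstein's first question.

**Theorem B.** Each of the following is undecidable for torsion-free hyperbolic groups $G$, even if a finite $K(G,1)$ is part of the input.

1. Whether $\check H^k(\partial G;\Bbbk)=0$, for any fixed $k\ge2$ and $\Bbbk\in\{\mathbb Z,\mathbb Q,\mathbb F_p\}$.
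2. Whether $\operatorname{cd}G\le n$, or equivalently $\dim\partial G\le n-1$, for any fixed $n\ge2$.
3. Whether $\partial G$ is homeomorphic to the Menger curve.

In particular, one cannot decide whether two hyperbolic groups have homeomorphic boundaries. Computation can also fail for a single group.

**Theorem C.**

1. For every $k\ge1$ there is a torsion-free hyperbolic group $G$ such that $\check H^k(\partial G)$ is not finitely generated over $\mathbb ZG$.
2. For every $k\ge2$ there is a torsion-free hyperbolic group $G$ for which one cannot decide whether a given finitely supported cocycle represents zero in $H^{k+1}(G;\mathbb ZG)\cong\check H^k(\partial G)$.
3. For every recursively enumerable set $\mathcal P$ of primes there is a torsion-free hyperbolic group $G$ with $\operatorname{cd}_{\mathbb Z}G=\operatorname{cd}_{\mathbb Q}G=3$ such that
$$p\in\mathcal P\iff\check H^2(\partial G;\mathbb F_p)=0\iff\operatorname{cd}_{\mathbb F_p}G\le2 .$$

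Part 1 answers the question of [DDJO]. It also shows that, in every positive degree, the finite presentation sought in Barrett's form of Epstein's question need not exist.

Epstein's second question has a positive answer. In the next theorem $G$ may have torsion.

**Theorem D.** There are algorithms which, given a hyperbolic group $G$, decide:

1. when $G$ is one-ended, whether a given finitely supported cocycle represents zero in $H^2(G;\mathbb ZG)\cong\check H^1(\partial G)$;
2. whether $\partial G$ has the Čech cohomology of $S^2$, or equivalently is homeomorphic to $S^2$;
3. whether $\partial G$ is homeomorphic to the Sierpiński carpet.

A proof of Cannon's conjecture has recently been announced [OAI]. Combined with [GMW], it would give another route to part 2 for torsion-free groups. Our proof does not use it.

Two things are not settled here. Theorem D(1) makes non-vanishing of $\check H^1(\partial G)$ semi-decidable for one-ended $G$, but I do not know whether it is decidable. Nor do I know whether cohomology $n$-spheres can be recognised for $n\ge3$.

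### Method

The starting point is the key idea of [Mac, §4]. The components of a cocompact subgraph are described by a finite digraph labelled by group elements, and each orbit of components is the coset space of a finitely generated subgroup. MacManus uses this to build algorithms. He remarks that the Rips construction could obstruct them, since these subgroups are not under control.

We use the idea in reverse. The top compactly supported cohomology of a branched manifold is generated by the components of its non-singular part, and the relations are recorded by a labelled adjacency graph. We prescribe this graph, and then force the stabiliser of every component to be the kernel of a Rips construction. The graph then becomes a presentation of $M$.

Theorem D uses the other ingredient of [Mac], which comes from [BM] and [Bar18]: paths in the Cayley graph can be projected to the boundary with computable error.

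## 2. Quoted results

Modules are left modules, and $\Bbbk$ is $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$. Hyperbolicity of a finite presentation is semi-decidable, and the procedure returns a hyperbolicity constant [Pap]. So for a hyperbolic group we can solve the word problem and construct a contractible Rips complex.

**(F1)** ([BM]; [Bro, Ch. VIII].) If a hyperbolic group $G$ acts properly and cocompactly on a contractible complex $E$, then there are isomorphisms of $G$-modules
$$\check H^k(\partial G;\Bbbk)\cong H^{k+1}(G;\Bbbk G)\cong H_c^{k+1}(E;\Bbbk).$$
If $G$ is torsion-free, then $\operatorname{cd}_\Bbbk G=\max\{n:H^n(G;\Bbbk G)\neq0\}$ and $\dim\partial G=\operatorname{cd}_{\mathbb Z}G-1$.

A family $\{H_i\}$ of subgroups is *malnormal* if $gH_ig^{-1}\cap H_j\ne1$ implies $i=j$ and $g\in H_i$.

**(F2)** ([Kap, Theorem C].) Every non-cyclic subgroup of a torsion-free hyperbolic group $A$ contains a free group of rank two which is malnormal and quasiconvex in $A$.

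**(F3)** (Dehn filling.) Let $\{H_1,H_2\}$ be a malnormal family of quasiconvex subgroups of a hyperbolic group $B$, and let $E'\subset B$ be finite. There is a finite set $\Phi\subset B\setminus\{1\}$ with the following property. Suppose that the subgroups $L_i\lhd H_i$ miss $\Phi$ and that the quotients $H_i/L_i$ are hyperbolic. Let $L$ be the normal closure of $L_1\cup L_2$ in $B$. Then:

- (a) $B/L$ is hyperbolic, each $H_i/L_i$ embeds in it, and $B\to B/L$ is injective on $E'$.
- (b) There are left transversals $T_i$ of $H_iL$ in $B$ such that $L$ is the free product of the groups $tL_it^{-1}$, for $i=1,2$ and $t\in T_i$.

Here $B$ is hyperbolic relative to $\{H_1,H_2\}$ by [Bow12, Theorem 7.11]. Part (a) is [Osi, Theorem 1.1 and Corollary 1.2]. Part (b) is [Sun, Theorem 2.5 and Remark 2.6]; see also [GMS, Theorem 4.8].

**(F4)** ([KK].) Let $G$ be a torsion-free hyperbolic group with one-dimensional boundary. If $G$ does not split over a trivial or cyclic subgroup and $\chi(G)\ge0$, then $\partial G$ is the Menger curve.

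**(F5)** There is a finite aspherical 2-complex $X_T$ whose fundamental group $T$ is non-elementary hyperbolic and has property (T). One can take a random presentation at density strictly between $1/3$ and $1/2$, by work of Gromov and Żuk; see [Oll, KoK].

## 3. A branched manifold with prescribed adjacency graph

Fix $d\ge3$.

**Lemma 3.1.** There is a closed connected oriented hyperbolic $(d-1)$-manifold $\Sigma$ with the following property. For every $n\ge1$ there is a compact connected oriented hyperbolic $d$-manifold $W(n)$ whose boundary is totally geodesic and consists of $n$ isometric copies of $\Sigma$ and $n$ of $-\Sigma$.

*Proof.* Millson [Mil] constructed a closed oriented hyperbolic $d$-manifold containing an embedded, oriented, non-separating totally geodesic hypersurface. Cut along it to obtain $V$, and let $\Sigma'$ be a component of $\partial V$.

The subgroup $\pi_1\Sigma'$ has infinite index in $\pi_1V$. It is the centraliser in $\pi_1V$ of the reflection in the corresponding hyperplane. The group generated by $\pi_1V$ and this reflection is finitely generated and linear, hence residually finite. So $\pi_1\Sigma'$ is separable, as in Long's argument [Lon], and its image in some finite quotient has index at least three. The corresponding finite cover $W$ of $V$ has at least three boundary components.

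Write $\partial W=\Sigma\sqcup B_0\sqcup B_1$, with $\Sigma$ connected and $B_0,B_1$ non-empty. Take copies of $W$ indexed by $j\in\mathbb Z/2n$, and orient copy $j$ with sign $(-1)^j$. Glue copy $j$ to copy $j+1$ by the identity of $B_{j\bmod2}$. The result is $W(n)$. ∎

Fix a triangulation of $W$. It determines triangulations of all the $W(n)$, which agree on the copies of $\Sigma$.

Now let $Q$ and $M$ be given. Write
$$M=\Big(\bigoplus_{i\in I}\mathbb ZQ\,e_i\Big)\Big/\langle\rho_j:j\in J\rangle,
\qquad
\rho_j=\sum_{\alpha:\,j(\alpha)=j}\varepsilon_\alpha\,q_\alpha\,e_{i(\alpha)},$$
where $\varepsilon_\alpha=\pm1$ and $q_\alpha\in Q$. We view this as a finite bipartite graph on $I\sqcup J$. Each term $\alpha$ is an edge from $j(\alpha)$ to $i(\alpha)$ with label $(\varepsilon_\alpha,q_\alpha)$. We may assume that $I\neq\emptyset$ and that every relation has at least one term.

We make two changes which do not affect $M$. First, for each relation $\rho_j$, add the relation $-\rho_j$. Second, add the relation
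$$\rho_0=\sum_{i\in I}\sum_{y}(ye_i-ye_i),$$
without cancelling any terms, where $y$ runs over $1$ and the generators of $Q$. Each vertex $i\in I$ now meets $n_i$ positive and $n_i$ negative edges, for some $n_i\ge1$.

Put $W_i=W(n_i)$. Index its boundary components $\partial_\alpha W_i$ by the edges at $i$, so that $\partial_\alpha W_i=\varepsilon_\alpha\Sigma$. Take a copy $\Sigma_j$ of $\Sigma$ for each $j\in J$. Form a space $X_Q$ from the disjoint union of all the $Q\times W_i$ and $Q\times\Sigma_j$ by identifying

$$\{qq_\alpha\}\times\partial_\alpha W_{i(\alpha)}\quad\text{with}\quad\{q\}\times\Sigma_{j(\alpha)}\tag{3.1}$$

for all $q$ and $\alpha$. The edges of $\rho_0$ make $X_Q$ connected. The group $Q$ acts freely on the left, and $X_0=Q\backslash X_Q$ is a finite complex which can be constructed from the input.

Locally, $X_0$ is a union of finitely many hyperbolic half-spaces glued along their boundary hyperplane. It is therefore locally CAT$(-1)$ [BH, Ch. II.11]. Hence it is aspherical and has hyperbolic fundamental group. It is also a graph of spaces with $\pi_1$-injective edge maps, so each $\pi_1W_i$ embeds in $\pi_1X_0$.

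Put
$$X=X_0\vee X_T,\qquad A=\pi_1X=\pi_1X_0*T.$$
Then $X$ is finite and aspherical, and $A$ is hyperbolic. The cover $X_Q$ defines an epimorphism $\pi_1X_0\to Q$. Extend it trivially over $T$ to obtain $\varphi:A\to Q$. Choose base paths, and let $S_1,\dots,S_m$ be the subgroups $\pi_1W_i$ $(i\in I)$ together with $T$. These are finitely generated non-abelian subgroups of $\ker\varphi$.

## 4. An aspherical Rips construction

We need a version of the constructions of Rips [Rip] and Belegradek–Osin [BO] which changes the classifying space only by adding 2-cells. Related control of classifying spaces appears in [Are] and [PS].

**Lemma 4.1.** Let $F$ be a malnormal quasiconvex subgroup of a hyperbolic group $A$, and let $C$ be a finitely generated free group. Then $H=F*C$ is malnormal and quasiconvex in $A*C$.

*Proof.* Word length in a free product is the sum of the syllable lengths. So $H$ is undistorted, hence quasiconvex.

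In the Bass–Serre tree of $A*C$, let $\mathcal T$ be the subtree formed by the $H$-translates of the base edge. Edge stabilisers are trivial, so $\mathcal T$ and $g\mathcal T$ share an edge only if $g\in H$.

Suppose that $1\neq x\in H\cap gHg^{-1}$. Then $x$ preserves both subtrees. If $x$ is hyperbolic, both contain its axis, so $g\in H$. Otherwise both contain its unique fixed vertex $v$. If $v$ is of type $C$, both contain every edge at $v$, and again $g\in H$. If $v$ is of type $A$, write $v=hv_A=gh'v_A$, where $v_A$ is the base vertex and $h,h'\in H$. Then $a=h^{-1}gh'\in A$ and $h^{-1}xh\in F\cap aFa^{-1}$. Hence $a\in F$ and $g\in H$. ∎

**Lemma 4.2.** Let $X$ be any finite aspherical complex with hyperbolic fundamental group $A$. Let $S\le A$ be non-abelian, and let $E,E'\subset A$ be finite. One can attach finitely many 2-cells to $X$, along elements of $\langle S\cup E\rangle$, so that:

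- the new complex is aspherical and has hyperbolic fundamental group;
- in this group the image of $E$ lies in the image of $S$;
- the quotient map is injective on $E'$.

*Proof.* Write $E\setminus S=\{r_1,\dots,r_n\}$. By (F2), $S$ contains a non-abelian free group which is malnormal and quasiconvex in $A$. This free group contains a malnormal subgroup of rank four, for instance a generic one [Jit]. Write that subgroup as $F_1*F_2$, with both factors of rank two. Then $\{F_1,F_2\}$ is a malnormal family of quasiconvex subgroups of $A$, both contained in $S$.

Introduce new letters $z_j,z_j'$ for $1\le j\le n$, and put $y_j=z_jr_jz_j'$. Writing $F(\cdot)$ for the free group on the indicated letters, set
$$B=A*F(z,z'),\qquad H_1=F_1*F(z,z'),\qquad H_2=F_2*F(y).$$

*Step 1: $\{H_1,H_2\}$ is a malnormal family of quasiconvex subgroups of $B$.*

Lemma 4.1 applies directly to $H_1$. Since $B=A*F(y,z')$, it also applies to $F_2*F(y,z')$, of which $H_2$ is a free factor. So each $H_i$ is malnormal and quasiconvex.

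It remains to show that no non-trivial $x\in H_2$ is conjugate into $H_1$. Take $x$ cyclically reduced in $F_2*F(y)$. If $x\in F_2$, such a conjugacy would make $x$ conjugate in $A$ to an element of $F_1$, which is impossible. Otherwise substitute $y_j=z_jr_jz_j'$. No letters cancel, so the cyclically reduced form of $x$ in $A*F(z,z')$ has some $r_j^{\pm1}$ as an $A$-syllable. In the cyclically reduced form of an element of $H_1$, every $A$-syllable lies in $F_1\le S$. Since $r_j\notin S$, the conjugacy theorem for free products finishes the step.

*Step 2: filling.*

Let $\Phi$ be given by (F3). As $F_i$ is non-abelian and free, there is a retraction $H_i\to F_i$ which kills no element of $\Phi$: send the remaining basis elements to sufficiently long words with small overlaps. Let $L_i$ be its kernel. Write $w_j,w_j'\in F_1$ and $w_j''\in F_2$ for the images of $z_j,z_j'$ and $y_j$. Put
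$$R_1=\{z_jw_j^{-1},\ z_j'(w_j')^{-1}\}_j,\qquad R_2=\{y_j(w_j'')^{-1}\}_j .$$
By (F3a), $B/L$ is hyperbolic and $E'$ injects into it. Eliminating the new letters shows that $B/L$ is obtained from $A$ by imposing the relations

$$w_jr_jw_j'=w_j''\qquad(1\le j\le n).\tag{4.1}$$

In particular, the image of each $r_j$ lies in the image of $S$.

*Step 3: asphericity.*

Let $X'$ be the wedge of $X$ with $2n$ circles, so that $X'$ is a $K(B,1)$. Attach 2-cells along $R_1\cup R_2$ to obtain $X''$.

Since $H_i=F_i*F(R_i)$, the group $L_i$ is free on $\{frf^{-1}:f\in F_i,\ r\in R_i\}$. By (F3b), $L$ is free on the elements
$$(tf)\,r\,(tf)^{-1}\qquad(i=1,2;\ t\in T_i,\ f\in F_i,\ r\in R_i).$$
For each $i$, the products $tf$ represent every element of $B/L$ exactly once, by (F3a).

The cover of $X'$ corresponding to $L$ is a $K(L,1)$, so it has no homology above degree one. The universal cover of $X''$ is obtained from it by attaching the lifts of the new 2-cells. We have just seen that their boundaries form a basis of $H_1(L)$. So the universal cover of $X''$ is acyclic, hence contractible.

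Finally, cancel the $2n$ circles against the cells of $R_1$. This shows that $X''$ is homotopy equivalent to $X$ with 2-cells attached along the relations (4.1). ∎

Return to the data $X,A,\varphi,S_1,\dots,S_m$ of Section 3.

**Proposition 4.3.** One can algorithmically attach finitely many 2-cells to $X$ to obtain an aspherical complex $Y$ with the following properties. The group $G=\pi_1Y$ is hyperbolic, $\varphi$ descends to an epimorphism $G\to Q$ with non-trivial kernel $N$, and every $S_i$ maps onto $N$.

*Proof.* Since $Q$ is finitely presented, we can compute a finite set $E_0$ which normally generates $\ker\varphi$. Enlarge it to contain generators of every $S_i$. Let $E$ consist of $E_0$ and its conjugates by the generators of $A$ and their inverses.

Apply Lemma 4.2 successively to the images of $S_1,\dots,S_m$, each time with the image of $E$. Take $E'$ to contain $1$ and a non-trivial commutator from each $S_i$, so that these subgroups stay non-abelian. We obtain a complex $Y$, with fundamental group $G$, such that:

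1. $G$ is hyperbolic and the image of $S_1$ is non-trivial;
2. the new attaching loops lie in $\ker\varphi$;
3. the image of $E$ lies in the image of every $S_i$;
4. $Y$ is aspherical.

Any $Y$ satisfying these conditions has the required properties. Indeed, let $N$ be the subgroup generated by the image of $E_0$. By condition 3, $N$ equals the image of each $S_i$ and is normal. By condition 2 and the choice of $E_0$, we have $G/N=Q$.

To find $Y$, test all finite sets of attaching loops in parallel. Conditions 1–3 are semi-decidable. For condition 4, construct a contractible Rips complex $P$ for $G$. Check that no non-trivial element stabilises a simplex containing the vertex $1$; this is a finite check. The complex $Y$ is aspherical if and only if the check succeeds and $Y\simeq G\backslash P$. Homotopy equivalence of finite triangulated complexes is semi-decidable, by simplicial approximation of the maps and homotopies. So the search terminates. ∎

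## 5. Proof of Theorem A

Take $Y$, $G$ and $N$ from Proposition 4.3. The group $N$ is a non-trivial torsion-free quotient of $T$, so it is infinite and has property (T). By (F1), it remains to compute the cokernel of the coboundary map
$$C_c^{d-1}(\widetilde Y)\longrightarrow C_c^d(\widetilde Y).$$

The cover $N\backslash\widetilde Y$ contains $X_Q$. Let $U_{q,i}\subset\widetilde Y$ be the preimage of $\{q\}\times\operatorname{int}W_i$. It is an oriented $d$-manifold, and it is *connected*, because $\pi_1W_i$ maps onto the deck group $N$.

Every open $d$-simplex $\sigma$ of $\widetilde Y$ lies in exactly one $U_{q,i}$. Orient $\sigma$ accordingly, and write $\sigma^*$ for its indicator cochain. Define
$$\Psi:C_c^d(\widetilde Y)\to\bigoplus_{i\in I}\mathbb ZQ\,e_i,\qquad\Psi(\sigma^*)=qe_i\quad\text{for }\sigma\subset U_{q,i}.$$
This is a surjection of $\mathbb ZG$-modules. There are three kinds of $(d-1)$-cell $\tau$.

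- If $\tau$ lies in some $U_{q,i}$, its coboundary is $\pm(\sigma_1^*-\sigma_2^*)$, where $\sigma_1,\sigma_2$ are the two adjacent simplices. Since each $U_{q,i}$ is a connected manifold, these coboundaries generate exactly $\ker\Psi$.
- If $\tau$ lies over $\{q\}\times\Sigma_j$ and is positively oriented, then by (3.1) its coboundary maps under $\Psi$ to
$$\sum_{j(\alpha)=j}\varepsilon_\alpha\,qq_\alpha\,e_{i(\alpha)}=q\rho_j .$$
- Otherwise $d=3$, and $\tau$ lies over a 2-cell of $X_T$ or over one of the added 2-cells. It is not a face of any 3-cell, so its coboundary is zero.

Hence $\Psi$ induces an isomorphism $H_c^d(\widetilde Y)\cong M$. ∎

Tensor product is right exact, so these groups also satisfy

$$\check H^{d-1}(\partial G;\Bbbk)\cong H^d(G;\Bbbk G)\cong M\otimes_{\mathbb Z}\Bbbk.\tag{5.1}$$

## 6. Proofs of Theorems B and C

### Proof of Theorem B

Given a finite presentation of $Q$, let $M$ be the augmentation ideal of $\mathbb ZQ$. The Fox derivatives of the relators give a finite presentation of $M$. As an abelian group, $M$ is free of rank $|Q|-1$. So $M\otimes\Bbbk=0$ if and only if $Q$ is trivial, which is undecidable by the Adian–Rabin theorem [LS, Ch. IV].

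Apply Theorem A. Part 1 follows from (5.1) with $d=k+1$. Part 2 follows from (F1) with $d=n+1$.

For part 3, take $d=3$. If $Q\ne1$, then $\dim\partial G=2$, so $\partial G$ is not the Menger curve. Suppose that $Q=1$. Then $\operatorname{cd}G\le2$, and $G=N$ is infinite and has property (T). Consequently $G$ does not split and $b_1(G)=0$. In particular $G$ is not free, so $\operatorname{cd}G=2$ and $\dim\partial G=1$. Moreover $\chi(G)=1+b_2(G)>0$. By (F4), $\partial G$ is the Menger curve. ∎

### Proof of Theorem C(1)

Let $Q$ be Stallings' finitely presented group for which $H_3(Q;\mathbb Z)$ is not finitely generated [Sta]. Apply Theorem A with $M=\mathbb ZQ$ and $d=k+2$. Let $\mathcal Z$ be the module of cocycles in $C_c^{d-1}(\widetilde Y)$. There is an exact sequence
$$0\to\mathcal Z\to C_c^{d-1}(\widetilde Y)\to C_c^d(\widetilde Y)\to\mathbb Z[G/N]\to0,$$
whose two middle terms are finitely generated free $\mathbb ZG$-modules.

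Suppose that $\check H^k(\partial G)=H_c^{d-1}(\widetilde Y)$ is finitely generated. The coboundaries form a finitely generated module, so $\mathcal Z$ is finitely generated. Hence $\mathbb Z[G/N]$ has a free resolution which is finitely generated in degrees at most two. It follows that the abelian groups
$$H_j(N)=\operatorname{Tor}_j^{\mathbb ZG}(\mathbb Z,\mathbb Z[G/N])$$
are finitely generated for $j\le2$.

Consider the Lyndon–Hochschild–Serre spectral sequence of $N\to G\to Q$. The only differentials leaving the term $H_3(Q)$ land in $H_1(Q;H_1(N))$ and in a quotient of $H_0(Q;H_2(N))$. Both groups are finitely generated. The surviving subgroup is a quotient of the finitely generated group $H_3(G)$. So $H_3(Q)$ is finitely generated, a contradiction. ∎

### Proof of Theorem C(2)

Take $Q$ with unsolvable word problem, $M=\mathbb ZQ$ and $d=k+1$. Fix a cochain $c\in C_c^d(\widetilde Y)$ representing $1\in M$. For $g\in G$, the cocycle $gc-c$ is a coboundary if and only if $g$ maps to $1$ in $Q$. ∎

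### Proof of Theorem C(3)

Rings are associative and unital.

**Lemma 6.1.** If $R$ is a finitely presented ring, then $R^4$ is the additive group of a finitely presented module over $F\times F$, for some finitely generated free group $F$.

*Proof.* The matrix ring $M_2(R)$ is finitely presented. It is generated by the units $1+E_{21}$, $1+E_{12}$ and $1+rE_{12}$, where $r$ runs over the generators of $R$. So $M_2(R)=\mathbb ZF/\mathcal I$, with $\mathcal I$ a finitely generated two-sided ideal.

Let $F\times F$ act on $\mathbb ZF$ by $(a,b)x=axb^{-1}$. This is the permutation module on the cosets of the finitely generated diagonal subgroup, so it is finitely presented. The ideal $\mathcal I$ is a finitely generated submodule. ∎

**Lemma 6.2.** For every recursively enumerable set $\mathcal P$ of primes there is a finitely presented ring $R$ such that $R\otimes\mathbb Q\ne0$, and $R\otimes\mathbb F_p=0$ if and only if $p\in\mathcal P$.

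*Proof.* By Higman's embedding theorem [LS, Ch. IV], the amalgam of free groups
$$\langle a,s,b,t\mid s^{-p}as^p=t^{-p}bt^p\ \ (p\in\mathcal P)\rangle$$
embeds in a finitely presented group $\Delta$. Let $\Delta\times\Delta$ act on $\Delta$ by $(g,h)x=gxh^{-1}$. Put $\tau=(s,t)$, $\kappa=(a,b)$ and $x_n=\tau^n\cdot1$ for $n\in\mathbb Z$.

By the normal form theorem, the points $x_n$ are distinct. Also $\kappa^jx_n=x_n$ if and only if $s^{-n}a^js^n=t^{-n}b^jt^n$. So $x_n$ has an infinite $\kappa$-orbit whenever $n\notin\mathcal P$.

Define $R$ by adjoining generators $u,v,e,\theta,c,c'$ to $\mathbb Z[\Delta\times\Delta]$. Impose the relations $(g,g)u=u$, for each generator $g$ of $\Delta$, and
$$vu=1,\quad eu=u,\quad e\tau=\tau e,\quad\theta u=0,\quad\theta\tau-\tau\theta=\tau e,\quad c\theta+c'(\kappa-1)=1 .$$
By induction, $\theta\tau^nu=n\tau^nu$ for $n\ge0$. If $p\in\mathcal P$, then $\tau^{-p}\kappa\tau^p$ is diagonal, so $(\kappa-1)\tau^pu=0$. The last relation then gives $\tau^pu=p\,c\tau^pu$. Multiplying on the left by $v\tau^{-p}$ shows that $1\in pR$. Hence $R\otimes\mathbb F_p=0$.

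Now let $\Bbbk$ be $\mathbb Q$, or $\mathbb F_p$ with $p\notin\mathcal P$. We make the $\Bbbk$-vector space $V$ with basis $\Delta\times\mathbb N$ into an $R$-module.

- The group $\Delta\times\Delta$ acts on the first coordinate.
- The element $u$ acts as an isomorphism from $V$ onto the span of $\{1\}\times\mathbb N$, and $v$ acts as a left inverse.
- The element $e$ acts as the coordinate projection onto the span of all the $(x_n,l)$.
- The element $\theta$ multiplies $(x_n,l)$ by $n$ and fixes the other basis vectors.

All the relations except the last now hold. The kernel of $\theta$ is spanned by the $(x_n,l)$ with $n=0$ in $\Bbbk$. No such $n$ lies in $\mathcal P$, so these basis vectors have infinite $\kappa$-orbits. Vectors have finite support, so $\ker\theta\cap\ker(\kappa-1)=0$. Thus $(\theta,\kappa-1):V\to V\oplus V$ has a left inverse, which defines $c$ and $c'$. Hence $R\otimes\Bbbk\ne0$. ∎

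Apply Theorem A, with $d=3$, to the module supplied by these two lemmas. By (5.1), $\check H^2(\partial G;\Bbbk)\cong(R\otimes\Bbbk)^4$. Theorem C(3) now follows from (F1). ∎

## 7. Proof of Theorem D

One-endedness is decidable [DG], and it is necessary for a positive answer in parts 2 and 3. So let $G$ be one-ended.

Enlarge the generating set so that the flag complex $P$ of the Cayley graph $\Gamma$ is a Rips complex with sufficiently large parameter. Then $P$ is contractible, and $\overline P=P\cup\partial G$ is a compact absolute retract in which $\partial G$ is a Z-set [BM, Theorem 1.2]. This means that a homotopy starting at the identity of $\overline P$ moves $\overline P$ instantly into $P$.

Write $|x|=\operatorname{dist}(1,x)$, and let $B(r)$ be the set of vertices with $|x|\le r$. Write $(x|y)$ for the Gromov product at $1$, and $\partial^*$ for the coboundary. Compute an integer $\delta\ge1$ such that
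$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta\qquad\text{for all }x,y,z\in\Gamma.$$

By [BM, §3] and the cut point theorem of Bowditch and Swarup [Swa], $\partial G$ is a locally connected continuum without cut points. By the same results there is an integer $C$ such that the following hold for all vertices $o,x,y$.

- **(V)** Some geodesic ray from $o$ passes within $C$ of $x$.
- **(‡)** If $\operatorname{dist}(x,y)\le m$, then $x$ and $y$ are joined by a path of length at most $\ell(m)$ on which $\operatorname{dist}(o,\cdot)\ge\min\{\operatorname{dist}(o,x),\operatorname{dist}(o,y)\}-C$. The number $\ell(m)$ depends only on $m$.

Bestvina and Mess state (‡) for points equidistant from $o$. The general case follows by first moving the farther point towards $o$.

### 7.1. Pushing paths to the boundary

The next lemma is a form of the path projection of [BM], which is used algorithmically in [Bar18] and [Mac, Lemma 3.5].

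**Lemma 7.1.** One can compute a constant $D$ and a continuous map $f:\Gamma\to\Gamma$, sending vertices to vertices and edges to edge paths, such that
$$\operatorname{dist}(p,f(p))\le D\quad\text{and}\quad|f(p)|\ge|p|+\delta\qquad\text{for all }p\in\Gamma.$$

*Proof.* Put $b_o(x)=\operatorname{dist}(o,x)-|o|=|x|-2(o|x)$. Search for positive integers $t$ and $a<r$ such that, for every $o\in B(r)$:

- (i) some $x\in B(a)$ has $b_o(x)\ge t+2\delta$;
- (ii) any two vertices of $B(a+1)$ with $b_o\ge t-1-2\delta$ are joined by an edge path whose vertices lie in $B(r)$ and satisfy $b_o\ge3\delta+1$.

Each triple is tested by a finite computation. By (V) and (‡), the triple
$$t=C+5\delta+2,\qquad a=t+2\delta+2C,\qquad r=a+1+\ell(2a+2)$$
passes the test. So the search terminates.

If $|o|>r$, let $o'$ be the vertex with $|o'|=r$ on a geodesic from $1$ to $o$. Then $(o|o')=r$, so hyperbolicity gives $|b_o-b_{o'}|\le2\delta$ on $B(r)$. Hence for *every* vertex $o$ there is $x\in B(a)$ with $b_o(x)\ge t$, and any two vertices of $B(a+1)$ with $b_o\ge t-1$ are joined through vertices of $B(r)$ with $b_o\ge\delta+1$.

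Take $o=g^{-1}$, so that $b_o(x)=|gx|-|g|$. Choose $f(g)\in gB(a)$ with $|f(g)|\ge|g|+t$. For an edge with endpoints $g,g'$, the vertices $f(g)$ and $f(g')$ lie in $gB(a+1)$ and have length at least $|g|+t-1$. Map the edge to a path joining them through vertices of $gB(r)$ of length at least $|g|+\delta+1$. Make each choice by taking the first valid option in a fixed enumeration. Then $f$ is computable, and $D=r+2$ works. ∎

Write $p_j=f^j(p)$. Then $(p_j|p_{j+1})\ge|p|+j\delta-D$. Downward induction on $i$ gives
$$(p_i|p_j)\ge|p|+i\delta-D-\delta\qquad(i<j).$$
So the maps $f^j$ converge uniformly to a continuous map $f^\infty:\Gamma\to\partial G$. Applying hyperbolicity to the chain $p,p_j,q_j,q$, with $j$ large, gives

$$f^\infty(p)=f^\infty(q)\ \Longrightarrow\ (p|q)\ge\min\{|p|,|q|\}-D-3\delta.\tag{7.1}$$

**Proof of Theorem D(1).** Regard $f$ as a chain map on $C_0(P)$ and $C_1(P)$. For a vertex $g$, let $\eta(g)$ be a geodesic from $g$ to $f(g)$. For an edge $e$ at $g$, the 1-cycle $fe-e-\eta\partial e$ has its vertices in $gB(D+2)$.

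By linear algebra, find $D'$ such that every 1-cycle with vertices in $B(D+2)$ bounds a 2-chain with vertices in $B(D')$. Let $\eta(e)$ be a filling of $fe-e-\eta\partial e$ with vertices in $gB(D')$. Then $f-1=\partial\eta+\eta\partial$ on $C_1(P)$. Put
$$h=-\sum_{j\ge0}\eta f^j.$$
For a vertex or edge $\sigma$, the $j$-th term of $h(\sigma)$ lies at distance at least $\operatorname{dist}(1,\sigma)+j\delta-D-D'-1$ from $1$. So $h$ takes values in locally finite chains, and $\partial h+h\partial=1$ on $C_1(P)$. The same estimate shows that, for every finitely supported cochain $\omega$, the cochain $\omega h$ is finitely supported and computable.

Let $\omega$ be a finitely supported 2-cocycle. Suppose that $\omega=\partial^*\beta$ with $\beta$ finitely supported. Then
$$\beta=\beta\partial h+\beta h\partial=\omega h+\partial^*(\beta h),$$
so $\omega=\partial^*(\omega h)$. Thus $\omega$ is zero in $H_c^2(P)$ if and only if $\omega=\partial^*(\omega h)$. This can be checked. ∎

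Call a space *planar* if it embeds in $S^2$.

**Lemma 7.2.** Non-planarity of $\partial G$ is semi-decidable.

*Proof.* Search for a map $\gamma:K\to\Gamma$, where $K$ is $K_5$ or $K_{3,3}$, which sends edges to edge paths and satisfies
$$(p|q)<\min\{|p|,|q|\}-D-3\delta-2$$
whenever $p,q$ are vertices on the images of disjoint edges.

Suppose that $\gamma$ exists. Every point of $\Gamma$ is within $1/2$ of a vertex, so (7.1) shows that $f^\infty\gamma$ sends disjoint edges to disjoint sets. By the Hanani–Tutte theorem, no map $K\to S^2$ has this property. So $\partial G$ is not planar.

Conversely, Claytor's theorem [Cla] says that a non-planar locally connected continuum without cut points contains a copy of $K_5$ or $K_{3,3}$. Suppose that $\partial G$ contains such a copy. Its edges have neighbourhoods in $\overline P$ such that Gromov products between the neighbourhoods of disjoint edges are bounded above. Push the graph slightly into $P$ by the Z-set homotopy, and then into $\Gamma$ by cellular approximation. If the push is small enough, the edges stay in their neighbourhoods and avoid any prescribed ball. This gives the required $\gamma$. ∎

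### 7.2. The sphere

The implication (b)⇒(a) below follows the ideas of [BM, §4] and [Bes96]. We include a proof to cover groups with torsion.

**Lemma 7.3.** The following are equivalent, and they are semi-decidable.

- (a) $\partial G\cong S^2$.
- (b) $\partial G$ has the rational Čech cohomology of $S^2$.
- (c) For some character $\chi:G\to\mathbb Q^\times$, there is a $G$-equivariant chain homotopy equivalence $C_c^{3-*}(P;\mathbb Q)\simeq C_*(P;\mathbb Q)\otimes\mathbb Q_\chi$.

*Proof.* Clearly (a) implies (b), and (c) implies (b) by (F1).

Cell stabilisers are finite, so the complexes in (c) are bounded complexes of finitely generated projective $\mathbb QG$-modules. Assume (b), and define $\chi$ by $H_c^3(P;\mathbb Q)=\mathbb Q_\chi$. Each complex then has homology $\mathbb Q_\chi$, concentrated in degree zero. So they are chain homotopy equivalent, and (c) holds.

The maps and homotopies in (c) are determined by their values on finitely many simplices. The required identities can be checked using the word problem. So (c) is semi-decidable.

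It remains to deduce (a) from (b) and (c). We use the Kline sphere characterisation [Bin]: a non-degenerate locally connected continuum which is separated by every simple closed curve, but by no pair of points, is $S^2$.

Suppose that $\{x,y\}$ separates $\partial G$. There are no cut points, so every complementary component has both $x$ and $y$ in its closure. Hence $\partial G$ is a union of two continua meeting in $\{x,y\}$. The Mayer–Vietoris sequence gives $\check H^1(\partial G;\mathbb Q)\neq0$, contrary to (b).

Now let $J\subset\partial G$ be a simple closed curve, and suppose that it does not separate. Call a possibly infinite rational chain or cochain *$J$-supported* if the closure of its support meets $\partial G$ only in $J$. The maps and homotopies in (c) move supports a bounded distance. So they extend to infinite chains and cochains and preserve this condition. Hence $H^1$ of the $J$-supported cochains is isomorphic to $H_2$ of the $J$-supported chains. We show that the first group is zero and the second is not.

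A $J$-supported 1-cocycle is $\partial^*u$ for some function $u$ on the vertices. Every $\xi\in\partial G\setminus J$ has arbitrarily small connected open neighbourhoods in $\overline P$. Their intersections with $P$ are connected, by the Z-set property. So $u$ is constant on the vertices near $\xi$. These values define a locally constant function on $\partial G\setminus J$, which must be a constant $c$. Then $u-c$ is $J$-supported. So the first group is zero.

By contractibility and the Z-set property, there is a map from the closed disc to $\overline P$ which sends the boundary homeomorphically to $J$ and the interior into $P$. A simplicial approximation on the interior gives a $J$-supported 2-cycle $z$.

Choose a neighbourhood $O$ of $J$ in $\overline P$ which retracts to $J$. Pull back a generator of $H^1(J;\mathbb Z)$ to a simplicial cocycle on the subcomplex of simplices contained in $O$. Extend it by zero to a cochain $\beta$, and put $\omega=\partial^*\beta$. The support of $\omega$ avoids a neighbourhood of $J$. So $\omega$ pairs with $J$-supported chains by finite sums, and it vanishes on their boundaries. Stokes' formula on a large subdisc gives $\omega(z)=\pm1$. So the second group is non-zero, a contradiction. ∎

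In particular, $\partial G$ has the integral Čech cohomology of $S^2$ if and only if $\partial G\cong S^2$.

We need one more observation.

**(∗)** *If $\partial G\subset S^2$ has non-empty interior, then $\partial G=S^2$.*

Indeed, every $G$-orbit in $\partial G$ is dense, so every point of $\partial G$ has a neighbourhood homeomorphic to $\mathbb R^2$. By invariance of domain, $\partial G$ is open in $S^2$. It is also closed.

**Proof of Theorem D(2).** Run three searches in parallel:

- for the equivalence in Lemma 7.3(c);
- for a non-zero class in $\check H^1(\partial G)$, using part 1;
- for a proof of non-planarity, using Lemma 7.2.

If the first succeeds, answer yes. If either of the others succeeds, answer no. These answers are correct, so we need only prove termination.

Suppose that the last two searches never succeed. Then $\partial G$ embeds in $S^2$ and $\check H^1(\partial G)=0$. By Alexander duality, $S^2\setminus\partial G$ is connected or empty. Since $\partial G$ is a locally connected continuum without cut points, it contains a simple closed curve. One of the two discs bounded by this curve misses $S^2\setminus\partial G$. By (∗), $\partial G=S^2$, so the first search succeeds. ∎

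### 7.3. The carpet

**Proof of Theorem D(3).** By Bowditch [Bow98], $\partial G$ has a local cut point if and only if $G$ is virtually Fuchsian or splits over a two-ended subgroup. This is decidable by [Bar18]. If there is a local cut point, or if $\partial G\cong S^2$, answer no.

Otherwise $\partial G$ is a carpet if and only if it is planar. Indeed, if it is planar, then it is one-dimensional by (∗), and Whyburn's characterisation of the carpet applies [Why]. By Lemma 7.2, it remains to give a search which succeeds for carpets and which succeeds only for planar boundaries.

Search for a hyperbolic group $\widehat G$ with $\partial\widehat G\cong S^2$, and a homomorphism $G\to\widehat G$ which is a quasi-isometric embedding. The condition on $\partial\widehat G$ is decidable by part 2. The condition on the homomorphism is semi-decidable, by the local-to-global principle for quasigeodesics. If the search succeeds, then $\partial G$ is planar. Conversely, Kapovich and Kleiner [KK] proved that a hyperbolic group with carpet boundary is a quasiconvex subgroup of a hyperbolic group with boundary $S^2$. So the search succeeds for carpets. ∎
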